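\documentclass{amsart}

\usepackage{amssymb}
\usepackage{booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}[thm]{Step}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\map}{\rightarrow}
\newcommand{\Rb}{\overline{R}}
\newcommand{\rhob}{\overline{\rho}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[A uniform torsion bound]
{A Uniform Torsion Bound for the Unstable Homotopy Groups of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the $p$-primary torsion of $\pi_{n+k}(S^k)$ is annihilated by
$p^{O((\log n)^4)}$, uniformly in the dimension $k$ of the sphere.
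The proof combines the Goodwillie tower with a transfer argument
for relative Adams resolutions.
\end{abstract}

\maketitle

\section{Introduction}
\label{sctn:intro}

We are concerned with the orders of elements in the groups
\[
\pi_{n+k}(S^k),
\]
where the stem $n$ and the dimension $k$ are positive integers.
These groups are finitely generated, and they are finite unless $k$ is even
and $n = k-1$ \cite{Serre}. Fix a prime $p$. We say that an abelian group has
\emph{exponent at most $e$} if $p^e$ annihilates its $p$-primary torsion.

For a fixed sphere, the exponent is bounded independently of the stem
\cite{James} \cite{Toda}. On $S^{2m+1}$, the optimal bound is $m$ when $p$ is
odd \cite{CMN} \cite{Neisendorfer} \cite{Gray}, and Selick obtained the bound
$\frac{3}{2}m + O(1)$ when $p = 2$ \cite{Selick}. Since the groups stabilize
at $k = n+2$, these theorems give a bound that is linear in $n$ and uniform
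in $k$. For the stable groups, the slope of Adams's linear bound \cite{Adams}
was reduced in \cite{DM} \cite{Gonzalez} \cite{BHS}, and Burklund
\cite{Burklund} finally obtained a bound of the form $o(n)$. His proof relies
on the nilpotence theorem and gives no rate.

Explicit computations point to something much smaller. For example, the
$2$-primary stable groups in stems $82$ and $83$ are annihilated by $8$
\cite{BIX}. However, computations such as \cite{IWX} \cite{BIX} settle hidden
extensions one at a time, and they do not explain why long chains of
extensions by $p$ should be absent. We show that they are absent on all
spheres at once.

\begin{thm}
\label{thm:main}
For every prime $p$ and all $n, k \geq 1$, the group $\pi_{n+k}(S^k)$ has
exponent at most
\[
5 \left( 1 + \lfloor \log_p 2n \rfloor \right)^4.
\]
\end{thm}

The image of $J$ contains an element of order $p^r$ in the stem
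$2(p-1)p^{r-1} - 1$ \cite{AdamsJ}. Therefore, the largest exponent that
occurs in the first $n$ stems of any sphere lies between two powers of
$\log n$.

The proof of Theorem \ref{thm:main} is to bound the exponent of each layer in
the Goodwillie tower of $S^k$. Only $O(\log n)$ layers contribute to the
$n$-stem, and each is a summand of a Thom spectrum over the classifying space
of an elementary abelian group. We cut the Adams--Novikov filtration of such
a Thom spectrum at height roughly $\log_p n$. Below the cut, we compare an
Adams operation with a geometric self-map that satisfies a relation in the
Burnside ring. Above the cut, we use the following result, in which $F^s$
denotes the elements of Adams--Novikov filtration at least $s$.

\begin{thm}
\label{thm:high}
Let $L \geq 0$ be an integer with $p^{L+1} > 2$, and let $X$ be a connective
$p$-local spectrum. If $t < p^{L+1}$, then $F^{L+1} \pi_t X$ is annihilated
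by $p^b$, where
\[
b = \tfrac{1}{6} L (L+1)(L+5).
\]
\end{thm}

\begin{rmk}
Some hypothesis on the filtration is needed. Mathew constructed connective
spectra with torsion classes whose exponents grow linearly with their degrees
\cite{Mathew}.
\end{rmk}

Table \ref{tab:bounds} lists the estimates that make up the proof of
Theorem \ref{thm:main}. The Thom spectra $Y(a,k)$ are defined in
Section \ref{sctn:tower}.

\begin{table}[ht]
\caption{Some exponent bounds \label{tab:bounds}}
\begin{tabular}{lll}
\toprule
group & bound & proof \\
\midrule
$F^{L+1} \pi_t X$ & $L(L+1)(L+5)/6$ & Section \ref{subsctn:MU} \\
$\pi_t Y(a,k) / F^{L+1}$ & $3(L+1)(a+1)^2$ & Proposition \ref{prop:low} \\
$\pi_t Y(a,k)$ & $4(L+1)^3$ & Proposition \ref{prop:layer} \\
kernel of suspension ($p=2$, $k$ odd) & $2$ & Lemma \ref{lem:kernel} \\
$\pi_{n+k}(S^k)$ & $5(L+1)^4$ & Section \ref{sctn:tower} \\
\bottomrule
\end{tabular}
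\end{table}

\subsection{Two consequences}

Barratt and Mahowald conjectured that the $2$-primary exponent of
$\pi_*(S^{2m+1})$ is $m$ if $m$ is congruent to $0$ or $3$ modulo $4$, and is
$m+1$ otherwise; see \cite{Selick}. The first part of the next result
establishes the conjectured upper bound in a range of stems that grows faster
than any power of $m$.

\begin{cor}
\label{cor:main}
\mbox{}
\begin{enumerate}
\item
The $2$-primary torsion of $\pi_{n+2m+1}(S^{2m+1})$ is annihilated by $2^m$
whenever $\log_2 n \leq (m/5)^{1/4} - 2$.
\item
If $X$ is a simply connected wedge of spheres, then $\pi_i(X)$ has exponent
at most $5(1 + \log_p 2i)^4$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is a special case of Theorem \ref{thm:main}. For part (2), Hilton's
theorem \cite{Hilton} expresses $\pi_i(X)$ as a direct sum of groups
$\pi_i(S^k)$.
\end{proof}

We do not determine the correct power of $\log n$ in Theorem \ref{thm:main},
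and we know of no examples that exceed $O(\log n)$. Also,
Theorem \ref{thm:high} bounds the orders of the elements of high filtration
but does not show that they vanish. In particular, it does not settle the
Hopkins--Smith conjecture on the Adams--Novikov vanishing curve, which is
discussed in \cite{Burklund}.

\subsection{Sources of the method}

The use of an Adams operation to bound the Adams--Novikov filtration
quotients of the sphere spectrum is due to Burklund
\cite[Proposition 2.5]{Burklund}. The appendix to that article, by Burklund
and Senger, uses the Goodwillie tower to obtain linear exponent bounds for
torsion spaces. The passage from $X(m)$ to $X(m+1)$ through Thom spectra over
the James filtration comes from the proof of the nilpotence theorem
\cite{DHS}, although we do not use that theorem. The description of the Euler
characteristic as a trace is from \cite{BG} \cite{DP}. Finally, the groups
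$E_R^f$ of Section \ref{subsctn:Ext} are an elementary substitute for the
synthetic homotopy groups of \cite{Pstragowski} \cite{BHS} \cite{BIX}.

\subsection{Organization}

Section \ref{sctn:high} proves Theorem \ref{thm:high}.
Section \ref{sctn:tower} deduces Theorem \ref{thm:main}, using several
computations that are postponed to Section \ref{sctn:computations}.
That section is independent of the other two, apart from notation.

\subsection{Notation}

All spectra and homotopy groups are localized at $p$. We write $S$ for the
sphere spectrum, $D$ for Spanier--Whitehead duality, and $v_p$ for the
$p$-adic valuation. Limits and colimits are homotopy limits and colimits.
A spectrum is $c$-connective if its homotopy groups vanish below degree $c$.
It has dimension at most $N$ if it is a bounded below CW spectrum with no
cells above degree $N$.

For a ring spectrum $R$, let $\Rb$ be the cofiber of the unit, and let
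$\Rb^f$ be its $f$-fold smash power. Let $I$ be the fiber of $S \map MU$.
Then $F^s \pi_t X$ is the image of $\pi_t(I^s \wedge X)$ in $\pi_t X$.

Throughout, $L \geq 0$ is an integer with $p^{L+1} > 2$, and
\[
N = 2p^{L+1} - 3.
\]

\section{Elements of high filtration}
\label{sctn:high}

Here is the idea behind Theorem \ref{thm:high}. Let $K$ be a finite complex
with only even cells. The composition
\[
S \map K \wedge DK \map S
\]
is multiplication by the number of cells of $K$. If $K \wedge DK$ had no
elements of high filtration in a range, then this number would annihilate the
elements of high filtration in $S$.

The difficulty is that we do not know of such a complex $K$ that is small
enough to be useful. However, a relative version exists for each step of
Ravenel's filtration
\[
S = X(1) \map X(2) \map X(3) \map \cdots \map MU,
\]
and only $L$ of the steps matter. We must then combine these steps without
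allowing the losses to multiply. We begin with the homological algebra that
accomplishes this.

\subsection{Relative Ext groups}
\label{subsctn:Ext}

In this section, $R$ and $R'$ are connective ring spectra whose unit maps
have $1$-connective cofibers. For $f \geq 1$, define
\[
E_R^f(W,Y) = \coker \left( [W, R \wedge \Rb^{f-1} \wedge Y] \map
[W, \Rb^f \wedge Y] \right).
\]
The connecting map identifies $E_R^f(W,Y)$ with the kernel of
\begin{equation}
\label{eq:kernel}
[W, \Sigma \Rb^{f-1} \wedge Y] \map [W, \Sigma R \wedge \Rb^{f-1} \wedge Y].
\end{equation}
A cofiber sequence $Y' \map Y \map Y''$ is \emph{$R$-split} if
$R \wedge Y' \map R \wedge Y$ has a retraction. Equivalently, the connecting
map $\partial: Y'' \map \Sigma Y'$ satisfies $R \wedge \partial = 0$.

\begin{lemma}
\label{lem:Ext}
\mbox{}
\begin{enumerate}
\item
If $Y$ is a retract of a spectrum of the form $R \wedge Y'$, then
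$E_R^f(W,Y)$ is zero.
\item
If $W$ has dimension at most $N$, and the cofiber of $Y \map Y'$ is
$(N+1)$-connective, then $E_R^f(W,Y) \map E_R^f(W,Y')$ is an isomorphism.
\item
If $Y' \map Y \map Y''$ is $R$-split and $f \geq 2$, then the kernel of
$E_R^f(W,Y') \map E_R^f(W,Y)$ is a quotient of $E_R^{f-1}(W,Y'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
In part (1), the multiplication of $R$ shows that \eqref{eq:kernel} is split
injective.

In part (2), the induced map on $[W, R \wedge \Rb^{f-1} \wedge -]$ is
surjective. The induced map on $[W, \Rb^f \wedge -]$ is bijective because
$\Rb^f$ is $1$-connective. Therefore, the cokernels agree.

For part (3), consider the map
\[
\partial_*: [W, \Rb^{f-1} \wedge Y''] \map [W, \Sigma \Rb^{f-1} \wedge Y'].
\]
Its image lies in $E_R^f(W,Y')$ because $R \wedge \partial = 0$. By
exactness, this image is the kernel in question. The composition of
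$\partial_*$ with the map from $[W, R \wedge \Rb^{f-2} \wedge Y'']$ factors
through $R \wedge \Rb^{f-2} \wedge \partial = 0$. Hence $\partial_*$ factors
through $E_R^{f-1}(W,Y'')$.
\end{proof}

\begin{defn}
A spectrum $Y$ is \emph{$(s,b)$-bounded relative to $R$} if
\[
p^b \cdot E_R^f(W, Y \wedge X) = 0
\]
for all $f > s$, all connective $X$, and all $W$ of dimension at most $N$.
\end{defn}

\begin{prop}
\label{prop:transitive}
Let $R \map R'$ be a unital map. Suppose that $S$ is $(s,b)$-bounded relative
to $R$, and that $R$ is $(s',b')$-bounded relative to $R'$. Then $S$ is
$(s+s', b+(s+1)b')$-bounded relative to $R'$.
\end{prop}

\begin{rmk}
It is essential that $s$ and $s'$ are added. The usual comparison of two
Adams filtrations would multiply $s+1$ by $s'+1$, which is too costly after
$L$ steps.
\end{rmk}

\begin{proof}
Let $X$ be connective, let $W$ have dimension at most $N$, and let
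$f > s+s'$. Write $Y_i = \Rb^i \wedge X$. The cofiber sequences
\[
Y_i \map R \wedge Y_i \map Y_{i+1}
\]
are $R'$-split, by means of $R' \wedge R \map R' \wedge R' \map R'$.
For $0 \leq i < s$, we have $f - i \geq 2$, and $p^{b'}$ annihilates
$E_{R'}^{f-i}(W, R \wedge Y_i)$. By Lemma \ref{lem:Ext}(3), the group
$p^{b'} E_{R'}^{f-i}(W,Y_i)$ is a subquotient of
$E_{R'}^{f-i-1}(W,Y_{i+1})$. Therefore, it is enough to show that
$p^{b+b'}$ annihilates $E_{R'}^{f-s}(W,Y_s)$.

Let $W'$ be the $N$-skeleton of $\Rb \wedge Y_s$. The composition
\[
\delta: W' \map \Rb \wedge Y_s \map \Sigma Y_s
\]
belongs to $E_R^{s+1}(W',X)$, so $p^b \delta = 0$. Let $Y^+$ be the cofiber
of $\Sigma^{-1} \delta$. Then multiplication by $p^b$ on $Y_s$ factors
through $Y^+$.

There is a map $Y^+ \map R \wedge Y_s$ with the same cofiber as
$W' \map \Rb \wedge Y_s$, and this cofiber is $(N+1)$-connective.
Lemma \ref{lem:Ext}(2) gives
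\[
E_{R'}^{f-s}(W,Y^+) \cong E_{R'}^{f-s}(W, R \wedge Y_s).
\]
This group is annihilated by $p^{b'}$ because $f - s > s'$.
\end{proof}

\subsection{The construction of an $X(m)$-module $Z$}
\label{subsctn:Z}

Recall that $X(m)$ is the Thom spectrum of
$\Omega SU(m) \map \Omega SU \simeq BU$. It is an $E_2$-ring spectrum with
$\pi_0 X(m) = \Z_{(p)}$. We need the following standard facts.
\begin{enumerate}
\item[(X1)]
The cofiber of $X(m) \map MU$ is $2m$-connective. For $m' \leq m$, we have
$X(m)_* X(m') = X(m)_*[b_1, \ldots, b_{m'-1}]$, compatibly as $m'$ varies
\cite[Section 1]{DHS} \cite[Section 9.1]{Ravenel92}.
\item[(X2)]
For $p^i \leq m < p^{i+1}$, the spectrum $X(m)$ is a wedge of suspensions of
a spectrum $T(i)$ that depends only on $i$ \cite[Theorem 6.5.1]{Ravenel86}.
\item[(X3)]
The Thom spectra of the fibers of $\Omega SU(m+1) \map \Omega S^{2m+1}$ form
a local system $\xi$ of $X(m)$-modules on $\Omega S^{2m+1}$. Its value at the
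basepoint is $X(m)$, and its colimit is $X(m+1)$
\cite[Theorem 1]{Beardsley}.
\end{enumerate}

Fix $m \geq 1$ and $r = p^j$. Write $R = X(m)$ and $R' = X(m+1)$. Let $B$ be
a topological group equivalent to $\Omega S^{2m+1}$. Let $M \map B$ be the
$(r-1)$st stage of the James filtration, so $M$ is a finite complex with one
cell in each of the dimensions $0, 2m, \ldots, 2m(r-1)$. The James splitting
\[
\Sigma^\infty_+ B \simeq \bigvee_{e \geq 0} S^{2me}
\]
identifies $\Sigma^\infty_+ M$ with the first $r$ summands. We will
repeatedly use that limits over the finite complex $M$ commute with colimits,
smash products, and base change.

\begin{step}
\label{step:Z}
Define a local system of $R$-modules on $M \times B$ by
\[
\Lambda(y,x) = \xi(y^{-1}x).
\]
Let
\[
Z = \lim_{y \in M} \colim_{x \in M} \Lambda(y,x), \qquad
Z' = \lim_{y \in M} \colim_{x \in B} \Lambda(y,x),
\]
and let $C$ be the cofiber of $Z \map Z'$.

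The map $(y,x) \mapsto (y, y^{-1}x)$ is an equivalence of $M \times B$ over
$M$. Therefore, $y \mapsto \colim_{x \in B} \Lambda(y,x)$ is the constant
local system with value $R'$, and
\[
Z' \simeq R' \wedge D(M_+).
\]
\end{step}

\begin{lemma}
\label{lem:split}
The cofiber sequence $Z \map Z' \map C$ is $R'$-split.
\end{lemma}

\begin{proof}
Consider the local system $\xi \wedge R'$ of modules over $R \wedge R'$. Its
colimit is $R' \wedge R'$. By (X1), this module is free on the classes
$1, b_m, b_m^2, \ldots$. Hence the inclusion of the fiber $R \wedge R'$ has a
retraction. The retraction is adjoint to a map from $\xi \wedge R'$ to a
constant local system. This map is an equivalence at the basepoint, so it is
an equivalence everywhere.

It follows that $\Lambda \wedge R'$ is constant on $M \times B$. Thus
$Z \wedge R' \map Z' \wedge R'$ is the smash product of
$R \wedge R' \wedge D(M_+)$ with the map $M_+ \map B_+$. The James splitting
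provides a retraction.
\end{proof}

\begin{step}
\label{step:kappa}
Let $c: \Sigma^\infty_+ B \map S^{2mr}$ be the projection from the James
splitting, and choose a null-homotopy of its restriction to $M$. We can view
$c$ as a map of constant local systems on $B$. Smashing with any local system
$\Phi$ on $B$ gives a map $\Phi \map \Sigma^{2mr} \Phi$, together with a
null-homotopy over $M$. Both are natural in $\Phi$. We obtain a natural map
\[
\kappa_\Phi:
\mathrm{cofiber} \left( \colim_M \Phi \map \colim_B \Phi \right) \map
\Sigma^{2mr} \colim_B \Phi.
\]
Take $\Phi = \Lambda(y,-)$ and pass to the limit over $y$. The result is a
map
\[
\kappa: C \map \Sigma^{2mr} Z'.
\]
\end{step}

\begin{lemma}
\label{lem:kappa}
The cofiber of $\kappa$ is $2mr$-connective.
\end{lemma}

\begin{proof}
Fix $y$, and let $\Phi = \Lambda(y,-)$. The cofiber of $\kappa_\Phi$ is a
connective $R$-module, so its connectivity can be measured after base change
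along $R \map H\Z_{(p)}$. This base change makes $\Phi$ constant because $B$
is simply connected. The map $\kappa_\Phi$ then becomes the cap product
\[
H_*(B,M) \map H_{*-2mr}(B)
\]
with the class of $c$.

We have $H_*(B) = \Z_{(p)}[g]$, where $g$ is primitive. Up to a unit, the cap
product takes $g^e$ to $\binom{e}{r} g^{e-r}$ for $e \geq r$. These
coefficients are non-zero, and they are units for $r \leq e < pr$ because $r$
is a power of $p$. Therefore, the cofiber of $\kappa_\Phi$ is
$2mpr$-connective. The limit over $M$ lowers connectivity by at most
$2m(r-1)$, and $2mpr - 2m(r-1) \geq 2mr$.
\end{proof}

\subsection{The maps $R \map Z \map R$}
\label{subsctn:trace}

The restriction of $\Lambda$ to the diagonal of $M \times M$ is constant with
value $R$, since $y^{-1}y$ is the basepoint.

\begin{step}
\label{step:trace}
Define $\alpha$ to be the composition
\[
R \map \lim_{y \in M} \Lambda(y,y) \map
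\lim_{y \in M} \colim_{x \in M} \Lambda(y,x) = Z,
\]
in which the second map includes the term $x = y$. Dually, define $\beta$ to
be the composition
\[
Z \simeq \colim_{x \in M} \lim_{y \in M} \Lambda(y,x) \map
\colim_{x \in M} \Lambda(x,x) \map R,
\]
in which the first map evaluates at $y = x$. Both are maps of $R$-modules.
\end{step}

\begin{lemma}
\label{lem:trace}
The composition $\beta \alpha$ is multiplication by $r$.
\end{lemma}

\begin{proof}
An $R$-module map from $R$ to itself is determined by an element of
$\pi_0 R = \Z_{(p)}$, which we may compute after base change to $H\Q$. This
makes $\xi$ constant, and hence it makes $\Lambda$ constant. Along the
diagonal, the resulting trivialization differs from the one in
Step \ref{step:trace} by a scalar. The scalar and its inverse occur once
each, so they cancel.

For the constant local system, $Z$ becomes $H\Q \wedge M_+ \wedge D(M_+)$,
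and $\alpha$ and $\beta$ become coevaluation and evaluation. Their
composition is the Euler characteristic of $M$, which is $r$.
\end{proof}

\begin{prop}
\label{prop:step}
If $2mp^j > N$, then $X(m)$ is $(1,j)$-bounded relative to $X(m+1)$.
\end{prop}

\begin{proof}
Let $X$ be connective, let $W$ have dimension at most $N$, and let
$f \geq 2$. By Lemma \ref{lem:trace}, it suffices to show that
$E_{R'}^f(W, Z \wedge X)$ is zero.

Step \ref{step:Z} and Lemma \ref{lem:Ext}(1) show that
$E_{R'}^f(W, Z' \wedge X)$ is zero. By Lemmas \ref{lem:split} and
\ref{lem:Ext}(3), the group $E_{R'}^f(W, Z \wedge X)$ is then a quotient of
$E_{R'}^{f-1}(W, C \wedge X)$. By Lemmas \ref{lem:kappa} and
\ref{lem:Ext}(2), the latter group is isomorphic to
$E_{R'}^{f-1}(W, \Sigma^{2mr} Z' \wedge X)$, which is also zero.
\end{proof}

\subsection{From $X(1)$ to $MU$}
\label{subsctn:MU}

\begin{proof}[Proof of Theorem \ref{thm:high}]
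The sphere is $(0,0)$-bounded relative to $X(1) = S$. We apply
Proposition \ref{prop:transitive} to each map in the sequence
\[
X(1) \map X(2) \map \cdots \map X(p^{L+1}-1) \map MU.
\]
There are three kinds of maps.

First, suppose that $m+1$ is not a power of $p$. By (X2), the spectrum $X(m)$
is a retract of a wedge of suspensions of $X(m+1)$. By
Lemma \ref{lem:Ext}(1), it is $(0,0)$-bounded relative to $X(m+1)$.

Second, suppose that $m+1 = p^i$ with $1 \leq i \leq L$. Since
$m \geq p^{i-1}$, we have $2m p^{L+2-i} > N$. By
Proposition \ref{prop:step}, the spectrum $X(m)$ is $(1, L+2-i)$-bounded
relative to $X(m+1)$. This map raises $s$ from $i-1$ to $i$, and it adds
$i(L+2-i)$ to $b$.

Third, the cofiber of $X(p^{L+1}-1) \map MU$ is $(N+1)$-connective by (X1).
Parts (1) and (2) of Lemma \ref{lem:Ext} show that $X(p^{L+1}-1)$ is
$(0,0)$-bounded relative to $MU$.

We conclude that $S$ is $(L,b)$-bounded relative to $MU$, where
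\[
b = \sum_{i=1}^{L} i(L+2-i) = \tfrac{1}{6} L(L+1)(L+5).
\]

Now let $x$ belong to $F^{L+1} \pi_t X$, and lift it to
$\pi_t(I^{L+1} \wedge X)$. The image of the lift in $\pi_t(I^L \wedge X)$
belongs to the subgroup $E_{MU}^{L+1}(S^{t+L+1}, X)$. The assumption
$p^{L+1} > 2$ implies that $L + 3 \leq p^{L+1}$, so $t+L+1 \leq N$.
Therefore, $p^b$ annihilates this image, and $p^b x = 0$.
\end{proof}

\section{The Goodwillie tower of a sphere}
\label{sctn:tower}

Call an integer $k \geq 2$ \emph{admissible} if $p$ and $k$ are both odd, or
if $p = 2$ and $k$ is even. Let $V = (\Z/p)^a$, and let $\rhob$ be its
reduced real regular representation. Define
\[
Y(a,k) = \Sigma^\infty \left( S^{k \rhob} \right)_{hV}.
\]
For admissible $k$, the representation $k\rhob$ underlies a complex
representation. Thus $Y(a,k)$ is the Thom spectrum of a complex vector bundle
over $BV$. It is $k(p^a-1)$-connective, its bottom homotopy group is
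$\Z_{(p)}$, and all of its other homotopy groups are finite.

Let $P_m$ be the $m$th Goodwillie approximation to the identity functor,
evaluated at $S^k$. The fiber of $P_m \map P_{m-1}$ is the infinite loop
space of a spectrum $\mathbb{D}_m$ of finite type. The connectivity of
$S^k \map P_m$ tends to infinity with $m$ \cite{Goodwillie}.

\begin{thm}[Arone--Mahowald \cite{AM}, Arone--Dwyer \cite{AD}]
\label{thm:AD}
Suppose that $k$ is odd or that $p = 2$. Then $\mathbb{D}_m$ is $p$-locally
trivial unless $m$ is a power of $p$, and $\mathbb{D}_{p^a}$ is a retract of
$\Sigma^{k-a} Y(a,k)$.
\end{thm}

The retract is the Steinberg summand, but we do not need to identify it. See
\cite[Theorem 6.7]{Kuhn} for a statement when $k$ is odd, and the
introduction of \cite{Behrens} when $p = 2$. We only use the theorem on
finitely generated homotopy groups, so it makes no difference whether it is
read $p$-locally or $p$-adically.

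\begin{prop}
\label{prop:layer}
Let $k$ be admissible, let $a \leq L$, and suppose that
$k(p^a-1) < t < p^{L+1}$. Then $\pi_t Y(a,k)$ has exponent at most
$4(L+1)^3$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:high}, the subgroup $F^{L+1}$ has exponent at most
$(L+1)^3$. By Proposition \ref{prop:low}, the quotient by this subgroup has
exponent at most $3(L+1)^3$.
\end{proof}

\begin{prop}
\label{prop:admissible}
Let $k$ be admissible, let $n \geq 1$, and let
$L = \lfloor \log_p 2n \rfloor$. Then $\pi_{n+k}(S^k)$ has exponent at most
$4(L+1)^4$.
\end{prop}

\begin{proof}
Note that $p^{L+1} > 2n \geq 2$. By Theorem \ref{thm:AD}, the group
$\pi_{n+k} \mathbb{D}_{p^a}$ is a summand of $\pi_{n+a} Y(a,k)$. It vanishes
unless $n + a \geq k(p^a-1)$. Since $k \geq 2$ and $a \leq p^a - 1$, this
inequality implies that
\[
a \leq p^a - 1 \leq n.
\]
Hence $a \leq L$ and $n + a \leq 2n < p^{L+1}$. In particular, at most $L+1$
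layers contribute.

Let $T_a$ be the torsion subgroup of $\pi_{n+k} P_{p^a}$, and let
$T_{-1} = 0$. It suffices to show that the kernel of $T_a \map T_{a-1}$ has
exponent at most $4(L+1)^3$. This kernel is the torsion subgroup of the image
of
\begin{equation}
\label{eq:layer}
\pi_{n+k} \mathbb{D}_{p^a} \map \pi_{n+k} P_{p^a}.
\end{equation}
If $n + a > k(p^a-1)$, then the source of \eqref{eq:layer} is finite, and
Proposition \ref{prop:layer} applies.

It remains to consider the case $n + a = k(p^a-1)$. Here $a \geq 1$, and the
source of \eqref{eq:layer} is torsion-free. For $a' < a$, the homotopy groups
of $\mathbb{D}_{p^{a'}}$ are finite except possibly in degree $kp^{a'} - a'$,
which is less than $kp^a - a = n+k$. Therefore, $\pi_{n+k+1} P_{p^{a-1}}$ is
finite, and it maps trivially to the source of \eqref{eq:layer}. It follows
that \eqref{eq:layer} is injective, so its image is torsion-free.
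\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
There is nothing to prove for $k = 1$, and
Proposition \ref{prop:admissible} covers admissible $k$. Let
$L = \lfloor \log_p 2n \rfloor$.

If $p$ is odd and $k$ is even, then Serre's splitting \cite{Serre} gives
\[
\pi_{n+k}(S^k) \cong \pi_{n+k-1}(S^{k-1}) \oplus \pi_{n+k}(S^{2k-1}).
\]
Both summands are homotopy groups of odd spheres in stems at most $n$, so
they have exponent at most $4(L+1)^4$.

If $p = 2$ and $k \geq 3$ is odd, consider the suspension
\[
\pi_{n+k}(S^k) \map \pi_{n+k+1}(S^{k+1}).
\]
The target has exponent at most $4(L+1)^4$, and the kernel is annihilated by
$4$ because of Lemma \ref{lem:kernel}. Finally,
$4(L+1)^4 + 2 \leq 5(L+1)^4$ since $L \geq 1$.
\end{proof}

\begin{rmk}
Only the layer $a = 0$ contributes in the stable range. There the same
argument gives an exponent that is cubic in $\log n$.
\end{rmk}

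\section{Computations}
\label{sctn:computations}

Let $\ell = p+1$, and let $x$ be the standard complex orientation of $MU$.
The orientation $[\ell](x)/\ell$ determines a map of ring spectra
$\psi: MU \map MU$. This Adams operation classifies the formal group law
$\ell^{-1} F(\ell x, \ell y)$, where $F$ is the universal formal group law.
Thus it acts on $\pi_{2u} MU$, and on $H_{2u}(MU;\Q)$, as multiplication by
$\ell^u$. Since $\psi$ preserves the unit, it induces a map $I \map I$ over
$S$. Let $\psi_s$ be the self-map of $MU \wedge I^s$ obtained by acting on
every factor.

\begin{lemma}
\label{lem:polynomial}
Let $\gamma$ be a self-map of a spectrum $Y$, and let $P$ be a polynomial
with integer coefficients. If $P(\psi_s \wedge \gamma)$ is zero on
$\pi_t(MU \wedge I^s \wedge Y)$, then $P(\gamma)$ carries $F^s \pi_t Y$ into
$F^{s+1} \pi_t Y$.
\end{lemma}

\begin{proof}
Let $z$ in $\pi_t(I^s \wedge Y)$ be a lift of an element $y$ of
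$F^s \pi_t Y$. Then $P(\psi^{\wedge s} \wedge \gamma) z$ is a lift of
$P(\gamma) y$. Its image in $\pi_t(MU \wedge I^s \wedge Y)$ is zero by
hypothesis, so it lifts further to $I^{s+1} \wedge Y$.
\end{proof}

For the next three results, fix $a \geq 0$ and an admissible $k$, and write
$Y = Y(a,k)$. Regard $V$ as the subgroup of $p$th roots of unity in the torus
$T = (S^1)^a$. Write $k\rhob$ as a sum of complex lines, and extend each line
to a representation of $T$. Let $U$ be the resulting representation of $T$.
If $H$ has index $p^c$ in $V$, then the complex dimension of $U^H$ is
\[
d_c = \tfrac{1}{2} k (p^c - 1).
\]

Raising each coordinate of $U$ to the $\ell$th power defines a self-map of
$S^U$. It is equivariant with respect to the $\ell$th power homomorphism of
$T$. That homomorphism is the identity on $V$, so we obtain a self-map
$\gamma$ of $Y = \Sigma^\infty (S^U)_{hV}$.

\begin{lemma}
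\label{lem:Burnside}
The map $\gamma$ satisfies $Q(\gamma) = 0$, where
\[
Q(X) = \prod_{c=0}^{a} \left( X - \ell^{d_c} \right).
\]
\end{lemma}

\begin{proof}
The ring of $V$-equivariant stable self-maps of $S^U$ is the Burnside ring of
$V$. An element of this ring is determined by its degrees on the fixed points
of all subgroups \cite{tomDieck}. If $H$ has index $p^c$, then the $\ell$th
power map has degree $\ell^{d_c}$ on the $H$-fixed points. Hence $Q$
annihilates it, and we can pass to homotopy orbits.
\end{proof}

\begin{lemma}
\label{lem:weights}
Let
\[
P_s(X) = \prod_i \left( X - \ell^{(t+s+i)/2} \right),
\]
where $i$ ranges over the integers $0 \leq i \leq a$ such that $t+s+i$ is
even. Then $P_s(\gamma)$ carries $F^s \pi_t Y$ into $F^{s+1} \pi_t Y$.
\end{lemma}

\begin{rmk}
When $a = 0$, we have $Y = S$ and $\gamma = 1$. In this case, the lemma
recovers the consequence of \cite[Proposition 2.5]{Burklund} for the
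$E_\infty$-page.
\end{rmk}

\begin{proof}
Let $\mu_1, \ldots, \mu_a$ be the $p$th powers of the coordinate characters
of $T$. Then $T/V$ is the product of the unit circles $S(\mu_j)$. For each
subset $J$ of $\{1, \ldots, a\}$, let
\[
U_J = U \oplus \bigoplus_{j \in J} \mu_j, \qquad
Y_J = \Sigma^\infty \left( S^{U_J} \right)_{hT}.
\]
The cofiber sequences $S(\mu_j)_+ \map S^0 \map S^{\mu_j}$ show that
\[
Y \simeq \Sigma^\infty \left( S^U \wedge (T/V)_+ \right)_{hT}
\]
is the total fiber of the cube $J \mapsto Y_J$.

The coordinatewise $\ell$th power maps of the spheres $S^{U_J}$ commute with
the inclusions between them, and they are equivariant with respect to the
$\ell$th power homomorphism of $T$. They define a self-map of the cube, which
we also call $\gamma$. On the total fiber, it is induced by the $\ell$th
power maps of $S^U$ and of $T/V$, so it agrees with the map $\gamma$ defined
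above. Consequently, $Y$ has a finite filtration that is compatible with
$\gamma$ and has layers
\[
\bigvee_{|J| = i} \Sigma^{-i} Y_J, \qquad 0 \leq i \leq a.
\]

Each $Y_J$ is the Thom spectrum of a complex vector bundle over $BT$, so it
has only even cells. The map $\gamma$ multiplies each class in $H^2(BT)$ by
$\ell$, and it multiplies the Thom class by $\ell^{\dim_\C U_J}$. Thus it
acts on $H_{2u}(Y_J;\Q)$ as multiplication by $\ell^u$.

The spectrum $\Sigma^s I^s \wedge Y_J$ also has only even cells. Therefore,
\[
\pi_t \left( MU \wedge I^s \wedge \Sigma^{-i} Y_J \right) =
MU_{t+s+i} \left( \Sigma^s I^s \wedge Y_J \right)
\]
is zero when $t+s+i$ is odd. When $t+s+i$ is even, this group embeds in
rational homology, where $\psi_s \wedge \gamma$ acts as multiplication by
$\ell^{(t+s+i)/2}$.

Each layer of the filtration is thus annihilated by the corresponding factor
of $P_s$. Hence $P_s(\psi_s \wedge \gamma)$ is zero on
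$\pi_t(MU \wedge I^s \wedge Y)$, and Lemma \ref{lem:polynomial} applies.
\end{proof}

\begin{prop}
\label{prop:low}
Let $a \leq L$, and suppose that $k(p^a-1) < t < p^{L+1}$. Then
$\pi_t Y / F^{L+1} \pi_t Y$ is annihilated by $p^e$, where
$e = 3(L+1)(a+1)^2$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:Burnside} and \ref{lem:weights}, both $Q(\gamma)$ and
$P_s(\gamma)$ act trivially on $F^s/F^{s+1}$. The resultant of $P_s$ and $Q$
lies in the ideal of $\Z[X]$ that they generate, so it also acts trivially.
Taking the product over $0 \leq s \leq L$, we find that $\pi_t Y / F^{L+1}$
is annihilated by
\begin{equation}
\label{eq:resultant}
\prod_{c=0}^{a} \; \prod_{i=0}^{a} \; \prod_{s}
\left( \ell^{(t+s+i)/2 - d_c} - 1 \right),
\end{equation}
where $s$ ranges over the integers $0 \leq s \leq L$ such that $t+s+i$ is
even.

Fix $c$ and $i$. The numbers $u = (t+s+i)/2 - d_c$ are consecutive integers.
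Let $K$ be the number of them, so $K \leq L/2 + 1$. They are positive because
$t > 2d_a$, and they are less than $p^{L+1}$ because $t < p^{L+1}$ and
$s + i \leq 2L \leq p^{L+1}$.

Suppose that $K \geq 1$, and choose $u_0$ among them with maximal valuation.
Then $v_p(u_0) \leq L$, and $v_p(u) \leq v_p(u - u_0)$ for $u \neq u_0$. The
product of these differences divides $(K-1)!$, so
\[
\sum_u v_p(u) \leq L + K - 1.
\]
For $\ell = p+1$, we have the elementary estimate
$v_p(\ell^u - 1) \leq 2 + v_p(u)$. Therefore, the inner product in
\eqref{eq:resultant} has valuation at most
\[
2K + (L + K - 1) \leq 3(L+1).
\]
There are $(a+1)^2$ choices of $c$ and $i$.
\end{proof}

\begin{lemma}
\label{lem:kernel}
Let $p = 2$, and let $k \geq 3$ be odd. The kernel of the suspension
$\pi_i(S^k) \map \pi_{i+1}(S^{k+1})$ is annihilated by $4$.
\end{lemma}

\begin{rmk}
The argument is classical in nature, and it is modeled on James's proof of
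his exponent theorem \cite{James}. We include it for completeness.
\end{rmk}

\begin{proof}
Let $J$ denote the James construction. The James--Hopf map induces a
$2$-local isomorphism
\[
\pi_{i+1}(JS^k, S^k) \cong \pi_{i+1}(J(S^k \wedge S^k))
\]
that is natural for based self-maps of $S^k$ \cite{James}. A map of degree
$-1$ has smash square of degree $1$, so it acts trivially on these groups.
The kernel of the suspension is the image of the left side under the boundary
map. Therefore, every element $x$ of this kernel satisfies
\[
(-\iota) \circ x = x,
\]
where $\iota$ is the identity of $S^k$.

Since $k$ is odd, the Whitehead square $w = [\iota,\iota]$ satisfies
$2w = 0$, and all Whitehead products of three or more copies of $\iota$
vanish. We apply Hilton's formula for composition with a sum \cite{Hilton}
\cite[Section XI.8]{Whitehead} twice. For the sum $\iota + (-\iota) = 0$, it
gives
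\[
0 = x + (-\iota) \circ x + w \circ z,
\]
where $z$ is the Hilton--Hopf invariant of $x$. For the sum $w + w = 0$, all
of the Whitehead product terms vanish, and it gives $2(w \circ z) = 0$. Thus
$2x = -(w \circ z)$, and $4x = 0$.
\end{proof}

\end{document}
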